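\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{mainthm}{Theorem \ref{thm:main}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ch}{\widehat{\mathbb C}}
\newcommand{\HH}{\mathbb H^3}
\newcommand{\T}{\mathbb T}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\G}{\mathcal G}
\newcommand{\U}{\mathcal U}

\begin{document}

\title{Proper Affine Deformations of Quasi-Fuchsian and Schottky Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A finitely generated torsion-free Fuchsian group is the linear part of a proper affine action on $\R^3$ exactly when it is not cocompact. We prove an analogue for Kleinian groups, in which the representation of $\PSL(2,\C)$ is allowed to vary. A quasi-Fuchsian closed surface group is the linear part of a proper affine action if and only if it is not Fuchsian, and every Schottky group is such a linear part. More generally, for a convex cocompact free product of surface groups and cyclic groups, the only obstruction is a round circle in the limit set.
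\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A complete affine manifold is the quotient of a vector space $V$ by a group of affine transformations acting freely and properly. Suppose that $V$ is a finite-dimensional representation of a Lie group $G$, and that $\Gamma\subset G$ is discrete. An {\em affine deformation} of $\Gamma$ on $V$ is an action of the form
\[
P\longmapsto \gamma P+u(\gamma),\qquad u(\gamma\eta)=u(\gamma)+\gamma u(\eta).
\]
A basic problem is to decide which groups $\Gamma$ have a proper one.

For Fuchsian groups the answer is classical. Margulis~\cite{Mar} found the first proper deformations of free groups on $\R^3$, and Drumm~\cite{Dr} showed that every finitely generated, torsion-free, non-cocompact Fuchsian group has one. Mess~\cite{Me} proved that a cocompact Fuchsian group has none; see also Goldman--Margulis~\cite{GM}. Labourie~\cite{L} extended this to all irreducible representations of $\PSL(2,\R)$.

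For Kleinian groups the known examples are special. Smilga~\cite{S} constructed proper deformations on $\mathfrak{sl}(2,\C)$ of Schottky groups with strongly contracting generators. Danciger--Gu\'eritaud--Kassel~\cite{DGK} obtained the first closed surface groups, with linear part a deformation of a right-angled reflection group. Recently, Bridgeman--Canary--Sambarino~\cite{BCS} described a neighborhood of the Fuchsian locus in which every non-Fuchsian point has a proper deformation on $\mathfrak{sl}(2,\C)$. This leaves open which quasi-Fuchsian groups, and which Schottky groups, occur as linear parts of proper affine actions.

We answer this question, allowing $V$ to be any representation of $\PSL(2,\C)$: all of them occur, except the cocompact Fuchsian groups. The representation that we construct depends on the group, and we have no bound on its dimension. In particular, we make no claim about the adjoint representation by itself.

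The translational parts are chosen so that one linear combination of Margulis invariants is uniformly positive. As in Goldman--Labourie--Margulis~\cite{GLM}, what can prevent such a choice is a geodesic current on which all the invariants vanish. For a quasi-Fuchsian group, the domain of discontinuity has two components. We show that the cocycles coming from one component, taken in all symmetric powers, force this current to be the Liouville current of the other. The two Liouville currents can be proportional only if the limit set is round.

Section~\ref{sec:margulis} builds the cocycles and reduces properness to a statement about currents. The cocycles are Eichler periods of Poincar\'e series, a construction that goes back to Bers~\cite{Be}. Section~\ref{sec:currents} studies these currents, using Runge's theorem and the theorem of F.\ and M.\ Riesz. Section~\ref{sec:fuchsian} extends the obstruction of Mess and Labourie to reducible representations. In Section~\ref{sec:main}, we combine these steps to prove the following.

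\begin{thm}\label{thm:main}
Let $\Gamma\subset\PSL(2,\C)$ be a non-elementary convex cocompact group which is a free product of closed surface groups and infinite cyclic groups. The following are equivalent:
\begin{enumerate}
\item $\Gamma$ has a proper affine deformation on some finite-dimensional real representation of $\PSL(2,\C)$;
\item $\Gamma$ has a proper affine deformation on a finite direct sum of representations $\Sym^{2k-2}(\C^2)$, $k\geq 2$;
\item the limit set of $\Gamma$ contains no round circle.
\end{enumerate}
In particular, these hold for every Schottky group, and for every quasi-Fuchsian closed surface group that is not Fuchsian.
\end{thm}

\section{Margulis invariants, Eichler cocycles}\label{sec:margulis}

Let $G=\PSL(2,\C)$, acting on $\HH$ and on its boundary $\Ch$. In this section and the next, $\Gamma\subset G$ is any torsion-free, non-elementary, convex cocompact group whose domain of discontinuity $\Omega$ is non-empty. Its limit set $\Lambda$ is then nowhere dense.

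Denote by $\G$ the set of oriented geodesics $\ell=(a,b)$ with both endpoints in $\Lambda$, and by $\U$ the set of their unit tangent vectors. The quotient $\Gamma\backslash\U$ is compact. A {\em current} is a $\Gamma$-invariant positive Radon measure $\mu$ on $\G$. Currents correspond to finite measures $m$ on $\Gamma\backslash\U$ that are invariant under the geodesic flow: the lift of $m$ to $\U$ is $d\mu\,dt$.

\subsection{Symmetric powers}

For $k\geq2$, let $V_k$ be the space of complex polynomials of degree at most $2k-2$, with the action
\[
(gP)(gz)=g'(z)^{k-1}P(z).
\]
This is the representation $\Sym^{2k-2}(\C^2)$.

Given an oriented geodesic $\ell=(a,b)$, choose $g\in G$ with $ga=0$ and $gb=\infty$. Let $\nu_\ell(P)$ be the coefficient of $z^{k-1}$ in $gP$. The maps $z\mapsto\lambda z$ preserve this coefficient, so $\nu_\ell$ does not depend on $g$. It is continuous in $\ell$, and
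\[
\nu_{g\ell}(gP)=\nu_\ell(P)\qquad(g\in G).
\]
If $u$ is a cocycle and $\ell$ is the axis of $\gamma$, then $\nu_\ell(u(\gamma))$ is the {\em Margulis invariant} of $\gamma$.

If $v$ is a tangent vector to $\Ch$ at a point $w\neq a,b$, set
\[
\zeta_\ell(v)=\frac{(a-b)\,v}{(w-a)(w-b)}.
\]
This is the value on $v$ of the form $d\log\frac{z-a}{z-b}$, so $\zeta_{g\ell}(gv)=\zeta_\ell(v)$. Finally, $|v|_x$ denotes the length of $v$ in the visual metric from $x\in\HH$.

\subsection{Cocycles from the domain of discontinuity}

Fix $k\geq 2$. For $x\in\HH$ and $w\in\C$, let $w^*$ be the other endpoint of the geodesic from $w$ through $x$, and set
\[
R_x(z,w)=\frac1{z-w}\left(\frac{z-w^*}{w-w^*}\right)^{2k-1}.
\]
The expression in parentheses is read as $1$ when $w^*=\infty$. A M\"obius transformation $g$ satisfies $gz-gw=j(z)j(w)(z-w)$, where $j^2=g'$. Therefore
\begin{equation}\label{eq:R}
R_{gx}(gz,gw)=g'(z)^{k-1}g'(w)^{-k}R_x(z,w).
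\end{equation}
As a function of $z$, the kernel $R_x$ has residue $1$ at $w$, so $R_x-R_y$ lies in $V_k$. For a tangent vector $v$ at $w$, define
\[
Q_{x,y}(v)=\big(R_x(\cdot,w)-R_y(\cdot,w)\big)\,v^k\in V_k.
\]
By~\eqref{eq:R}, this extends continuously to $w=\infty$, and $Q_{gx,gy}(gv)=gQ_{x,y}(v)$. By homogeneity in $v$, we have $\|Q_{x,y}(v)\|\leq C|v|_x^k$, where $C$ is locally bounded in $(x,y)$.

\begin{lemma}\label{lem:kernel}
Let $x(t)$ be a unit speed parametrization of $\ell$, let $w$ be distinct from its endpoints, and let $x(t_0)$ be the orthogonal projection of $w$ to $\ell$. Let $\beta(t)=c_k\cosh^{-2k}t$, where $c_k$ is chosen so that $\int_\R\beta=1$. Then
\[
\nu_\ell\big(Q_{x(s),x(t)}(v)\big)=\int_s^t\zeta_\ell(v)^k\,\beta(r-t_0)\,dr .
\]
The integrand has modulus at most $c_k|v|_{x(r)}^k$.
\end{lemma}

\begin{proof}
By equivariance, assume that $\ell=(0,\infty)$ and $x(t)=(0,e^t)$. Then $t_0=\log|w|$, $\zeta_\ell(v)=v/w$ and $w^*=-e^{2t}/\bar w$. Setting $\tau=|w|^2/(|w|^2+e^{2t})$, we get
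\[
R_{x(t)}(z,w)=\frac{1}{z-w}\Big(1-\tau+\tau\frac zw\Big)^{2k-1}.
\]
The Taylor coefficient of $z^{k-1}$ at $0$ is $-w^{-k}B(\tau)$, where
\[
B(\tau)=\sum_{j=0}^{k-1}\binom{2k-1}{j}\tau^j(1-\tau)^{2k-1-j}.
\]
We have $B(0)=1$ and $B(1)=0$, and $B'(\tau)$ is a constant multiple of $(\tau(1-\tau))^{k-1}$. Moreover,
\[
\frac{d\tau}{dt}=-2\tau(1-\tau),\qquad 4\tau(1-\tau)=\cosh^{-2}(t-t_0).
\]
Hence $\frac{d}{dt}B(\tau)=\beta(t-t_0)$, which gives the formula. The bound follows from $|v|_{x(t)}=|v/w|\cosh^{-1}(t-t_0)$, where $\cosh^{-1}$ means $1/\cosh$.
\end{proof}

Now suppose that $v$ is based at a point of $\Omega$. The series $\sum_{\gamma\in\Gamma}|\gamma v|_x^2$ converges, by the usual comparison with the total area of the disjoint translates of a small disc. Thus
\[
U(x,y)=\sum_{\gamma\in\Gamma}Q_{x,y}(\gamma v)
\]
converges locally uniformly. It satisfies
\[
U(x,y)+U(y,y')=U(x,y'),\qquad U(\gamma x,\gamma y)=\gamma U(x,y).
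\]
Fix a base point $o\in\HH$. Then $u(\gamma)=U(o,\gamma o)$ is a cocycle with values in $V_k$.

Summing the integrand of Lemma~\ref{lem:kernel} over the vectors $\gamma v$, we obtain a continuous function $F_{k,v}$ on $\Gamma\backslash\U$ such that, for every $\ell\in\G$,
\begin{equation}\label{eq:integral}
\nu_\ell\big(U(x(s),x(t))\big)=\int_s^tF_{k,v}(\dot x(r))\,dr .
\end{equation}
If $m$ corresponds to the current $\mu$, then unfolding the sum gives
\begin{equation}\label{eq:period}
\int_{\Gamma\backslash\U}F_{k,v}\,dm=\int_\G\zeta_\ell(v)^k\,d\mu(\ell).
\end{equation}
The same computation with absolute values shows that the right-hand side converges absolutely.

\subsection{A criterion for properness}

\begin{defn}
Let $\sigma$ be a current, or the restriction of a current to a Borel set. We say that $\sigma$ is {\em balanced at} $w\in\Omega$ if
\[
\int\zeta_\ell(v)^k\,d\sigma(\ell)=0
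\]
for every $k\geq2$ and every tangent vector $v$ at $w$. It is {\em balanced} if this holds at every point of $\Omega$.
\end{defn}

\begin{prop}\label{prop:proper}
If $\Gamma$ has no non-zero balanced current, then it has a proper affine deformation on some $V_{k_1}\oplus\dots\oplus V_{k_N}$.
\end{prop}

\begin{proof}
Let $\mathcal M$ be the compact convex set of invariant probability measures on $\Gamma\backslash\U$. Note that $F_{k,\lambda v}=\lambda^kF_{k,v}$ for $\lambda\in\C$. By~\eqref{eq:period} and the hypothesis, each $m\in\mathcal M$ satisfies $\int\re F_{k,v}\,dm\neq0$ for some pair $(k,v)$. By compactness, there are finitely many pairs $(k_i,v_i)$ such that the image of the map
\[
\mathcal M\longrightarrow\R^N,\qquad m\longmapsto\Big(\int\re F_{k_i,v_i}\,dm\Big)_{i}
\]
misses the origin. This image is compact and convex, so some linear form is positive on it. We absorb the coefficients of that form into the $v_i$. Then $F=\sum_i\re F_{k_i,v_i}$ has positive integral against every $m\in\mathcal M$.

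It follows that there are constants $c,C>0$ such that the integral of $F$ along any orbit segment of length $T$ is at least $cT-C$. Indeed, a limit of empirical measures of longer and longer segments lies in $\mathcal M$, so the averages of $F$ over long segments have a positive lower bound.

Let $V=\bigoplus V_{k_i}$, and let $U$ and $u$ be the direct sums of the maps constructed above. For $P=(P_i)\in V$, write $\nu_\ell(P)=\sum_i\re\nu_\ell(P_i)$.

There is a constant $D$ such that, whenever $d(o,\gamma o)$ is large, some $\ell\in\G$ passes first through a point $x$ within $D$ of $o$, then through a point $y$ within $D$ of $\gamma o$. To see this, fix distinct points $p,q\in\Lambda$. One of them has bounded Gromov product with $\gamma o$, seen from $o$. Likewise, one of $\gamma p,\gamma q$ has bounded Gromov product with $o$, seen from $\gamma o$. Let $\ell$ join the two chosen points.

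Both $\ell$ and $\gamma^{-1}\ell$ pass within $D$ of $o$, so $\nu_\ell$ and $\nu_{\gamma^{-1}\ell}$ are bounded independently of $\gamma$. Since
\[
u(\gamma)=U(o,x)+U(x,y)+\gamma\,U(\gamma^{-1}y,o),
\]
Equation~\eqref{eq:integral} yields
\[
\nu_\ell(u(\gamma))\geq c\,d(o,\gamma o)-C',
\]
with $C'$ independent of $\gamma$.

Suppose that $\gamma P+u(\gamma)=P'$, with $P$ and $P'$ in a given compact set. Then
\[
\nu_\ell(u(\gamma))=\nu_\ell(P')-\nu_{\gamma^{-1}\ell}(P)
\]
is bounded. Thus $d(o,\gamma o)$ is bounded, and only finitely many $\gamma$ occur.
\end{proof}

\section{Balanced currents on the limit set}\label{sec:currents}

We now determine where a balanced current can live. We use the following classical theorems; see, for instance,~\cite{Ga}.
\begin{itemize}
\item (Runge, Oka--Weil.) If $K\subset\C$ is compact with connected complement, then every function holomorphic near $K\times K$ is a uniform limit of polynomials on $K\times K$.
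\item (Walsh.) A function which is continuous on a closed Jordan domain in $\C$, and holomorphic inside, is a uniform limit of polynomials.
\item (F.\ and M.\ Riesz.) A finite complex measure on the unit circle $\T$ which annihilates $z^i$ for all $i\geq0$ is absolutely continuous.
\end{itemize}

\subsection{Moments}

Being balanced does not depend on the coordinate on $\Ch$. Suppose that the coordinate is chosen so that $\infty\in\Omega$. For a tangent vector $v$ at $\infty$, the function $\zeta_\ell(v)$ is a constant multiple of $a-b$. Hence, if $\sigma$ is a restriction of a current, then
\[
\hat\sigma=(a-b)^2\,\sigma
\]
is a finite complex measure on $\Lambda\times\Lambda$.

\begin{lemma}\label{lem:moments}
Suppose that $\infty\in\Omega$ and that $\sigma$ is carried by $K\times K$, where $K\subset\Lambda$ is compact. If $\sigma$ is balanced at all points near $\infty$, then $\hat\sigma$ annihilates $\C[a,b]$. Conversely, if $\hat\sigma$ annihilates $\C[a,b]$, then $\sigma$ is balanced at every point of $\Omega$ in the unbounded component of $\Ch\setminus K$.
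\end{lemma}

\begin{proof}
Put $s=(a+b)/2$ and $t=(a-b)/2$. Up to a constant factor, the integrals to be considered are
\[
\Phi_k(w)=\int\frac{t^k}{\big((w-s)^2-t^2\big)^k}\,d\sigma,\qquad k\geq2.
\]
They are holomorphic off $K$. In the expansion of the integrand at $\infty$, the coefficient of $w^{-2k-j}$ is
\[
\binom{2k+j-1}{j}t^ks^j+\sum_{1\leq i\leq j/2}c_{i,j,k}\,t^{k+2i}s^{j-2i},
\]
for certain constants $c_{i,j,k}$. By induction on $j$, all the $\Phi_k$ vanish near $\infty$ if and only if $\int t^ks^j\,d\sigma=0$ for all $k\geq2$ and $j\geq0$. This says exactly that $\hat\sigma$ annihilates $\C[a,b]$. The identity theorem gives the last assertion.
\end{proof}

\subsection{Components of the limit set}

For $A\subset\Ch$, let $\mu_A$ denote the restriction of $\mu$ to $A\times A$.

\begin{lemma}\label{lem:split}
Let $\mu$ be a balanced current. Let $J\subset\Omega$ be a Jordan curve, with complementary open discs $D$ and $D'$. Then $\mu(D\times D')=0$, and $\mu_D$ is balanced at every point of $\Omega\cap D'$.
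\end{lemma}

\begin{proof}
Let $\Omega_0$ be the component of $\Omega$ containing $J$, and choose the coordinate so that $\infty\in\Omega_0\cap D'$. The compact set $K=\Ch\setminus\Omega_0$ contains $\Lambda$ and has connected complement. By Lemma~\ref{lem:moments} and the Oka--Weil theorem, $\hat\mu$ annihilates every function holomorphic near $K\times K$.

The set $K$ is the disjoint union of the compact sets $K_1=K\cap D$ and $K_2=K\cap D'$. Take the function equal to $(a-b)^{-2}$ near $K_1\times K_2$, and to $0$ near the rest of $K\times K$. This gives $\mu(D\times D')=0$.

Next, take the function equal to a given polynomial near $K_1\times K_1$, and to $0$ near the rest. This shows that $\widehat{\mu_D}$ annihilates $\C[a,b]$. Since $D'$ lies in the unbounded component of the complement of $\Lambda\cap D$, Lemma~\ref{lem:moments} completes the proof.
\end{proof}

\begin{lemma}\label{lem:components}
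Let $\mu$ be a balanced current. The two endpoints of any geodesic in the support of $\mu$ lie in the same connected component of $\Lambda$. For each component $C$, the measure $\mu_C$ is balanced.
\end{lemma}

\begin{proof}
Let $\epsilon>0$. The component $C$ lies in a relatively open and closed subset of $\Lambda$, contained in the $\epsilon$-neighborhood of $C$. Thickening this subset, we find a connected open set $N_\epsilon\supset C$, contained in the same neighborhood and bounded by finitely many disjoint Jordan curves in $\Omega$. Its complement consists of disjoint closed discs, with interiors $D_0,\dots,D_r$.

If $a\in C$ and $b\in\Lambda\setminus C$, then for small $\epsilon$ one of these curves separates $a$ from $b$. By Lemma~\ref{lem:split}, the pair $(a,b)$ is not in the support of $\mu$.

Now fix $w\in\Omega$. For small $\epsilon$, the point $w$ lies in one of the discs, say $D_0$. Let $D_0'=\Ch\setminus\overline{D_0}$. The pairs separated by a boundary curve have measure zero, so
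\[
\mu_{N_\epsilon}=\mu_{D_0'}-\sum_{i=1}^r\mu_{D_i}.
\]
By Lemma~\ref{lem:split}, every term on the right is balanced at $w$. Letting $\epsilon\to0$ and using dominated convergence, we see that $\mu_C$ is balanced at $w$.
\end{proof}

\subsection{Jordan curves}

Suppose that the component $C$ is a Jordan curve, with complementary domains $\Omega_+$ and $\Omega_-$. Let $\varphi_+$ be a conformal map from the unit disc onto $\Omega_+$, and let $\varphi_-$ be a conformal map from the exterior of the unit disc onto $\Omega_-$. By Carath\'eodory's theorem, both extend to homeomorphisms of the closures. Let $\sigma_\pm$ be the pull-back of $\mu_C$ to $\T\times\T$ by $\varphi_\pm\times\varphi_\pm$.

The next argument is of a type familiar from the study of measures orthogonal to the bidisc algebra.

\begin{lemma}\label{lem:riesz}
If $\mu_C$ is balanced, then $\sigma_\pm(E\times E)=0$ for every Borel set $E\subset\T$ of Lebesgue measure zero.
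\end{lemma}

\begin{proof}
By symmetry it suffices to treat $\sigma_+$. Since $\Lambda$ is nowhere dense, we may assume that $\infty\in\Omega\cap\Omega_-$. Let $\tau$ be the pull-back of $\widehat{\mu_C}$ by $\varphi_+\times\varphi_+$. By Walsh's theorem, $\varphi_+^{-1}$ is a uniform limit of polynomials on $\overline{\Omega_+}$. Lemma~\ref{lem:moments} therefore gives
\[
\int_{\T\times\T}z_1^iz_2^j\,d\tau=0\qquad(i,j\geq0).
\]

For fixed $j$, the measure $A\mapsto\int_{A\times\T}z_2^j\,d\tau$ is absolutely continuous, by the Riesz theorem. So if $A$ is a null set, then $\int_{A\times\T}z_2^j\,d\tau=0$ for every $j\geq0$. By the Riesz theorem again, the measure $B\mapsto\tau(A\times B)$ is absolutely continuous.

Thus $\tau$ vanishes on every Borel rectangle in $E\times E$, and hence $|\tau|(E\times E)=0$. Since $|\widehat{\mu_C}|=|a-b|^2\mu_C$ and $\mu_C$ does not charge the diagonal, the lemma follows.
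\end{proof}

The last step is related to Bowen's rigidity theorem for quasi-circles~\cite{Bo2}. It uses Bonahon's identity for the Liouville current~\cite{Bon}.

\begin{prop}\label{prop:round}
Suppose that the Jordan curve $C$ is the limit set of a convex cocompact subgroup $\Delta\subset\Gamma$. If $\mu_C$ is balanced and non-zero, then $C$ is a round circle.
\end{prop}

\begin{proof}
Passing to a subgroup of index at most two, we may assume that $\Delta$ preserves $\Omega_+$ and $\Omega_-$. It acts cocompactly on each, so $\varphi_+$ conjugates it to the fundamental group of a closed hyperbolic surface $X$. The measure $\sigma_+$ is a geodesic current on $X$. Let $m_+$ be the corresponding invariant measure on $T^1X$, normalized to have mass one.

Let $E\subset\T$ be the set of points $\xi$ such that the rays ending at $\xi$ do not equidistribute in $T^1X$ for the Liouville measure. Asymptotic rays have the same averages, so this condition depends only on $\xi$. The geodesic flow is ergodic for the Liouville measure, so $E$ has Lebesgue measure zero.

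By Lemma~\ref{lem:riesz}, $m_+$-almost every orbit equidistributes for the Liouville measure in forward time or in backward time. By Birkhoff's theorem, the forward and backward averages of a continuous function $\psi$ agree $m_+$-almost everywhere, and their integral is $\int\psi\,dm_+$. Hence $m_+$ is the normalized Liouville measure. In other words, $\sigma_+$ is a positive multiple of
\[
L=\frac{|dz_1|\,|dz_2|}{|z_1-z_2|^2}.
\]
The same argument applies to $\sigma_-$. So the orientation-preserving homeomorphism $h=\varphi_-^{-1}\varphi_+$ of $\T$ satisfies $(h\times h)^*L=cL$ for some $c>0$.

For points $p,q,r,s$ in cyclic order, the numbers
\[
\lambda=L([p,q]\times[r,s]),\qquad\lambda'=L([q,r]\times[s,p])
\]
are logarithms of cross-ratios, and $e^{-\lambda}+e^{-\lambda'}=1$. The same identity for the images of these points under $h$ reads $e^{-c\lambda}+e^{-c\lambda'}=1$. Therefore $c=1$. Thus $h$ preserves cross-ratios, and extends to a M\"obius transformation preserving the unit disc.

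The maps $\varphi_+$ and $\varphi_-\circ h$ agree on $\T$. Together they define a homeomorphism of $\Ch$ which is holomorphic off $\T$. By Morera's theorem it is a M\"obius transformation, and it maps $\T$ onto $C$.
\end{proof}

\section{Cocompact Fuchsian groups}\label{sec:fuchsian}

For irreducible $V$, the following is due to Labourie~\cite{L}. As in~\cite{GM,L}, the reason is that the Margulis invariant has zero Liouville average. In general that invariant is vector-valued, and an additional argument is needed.

\begin{prop}\label{prop:mess}
Let $\Delta$ be a torsion-free cocompact lattice in $H=\PSL(2,\R)$, and let $V$ be a finite-dimensional real representation of $H$. No affine deformation of $\Delta$ on $V$ is proper.
\end{prop}

\begin{proof}
Let $a_t=\exp(tX)$ be the diagonal subgroup, acting on $Y=\Delta\backslash H$ as the geodesic flow. Write $V=V^+\oplus V^0\oplus V^-$ according to the signs of the eigenvalues of $X$.

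Let $u$ be the cocycle. Using a partition of unity, choose a smooth map $s:H\to V$ with $s(\gamma h)=\gamma s(h)+u(\gamma)$. For $Z\in\mathfrak{sl}(2,\R)$, viewed as a left-invariant vector field, the function $\omega_Z(h)=h^{-1}(Zs)(h)$ descends to $Y$. Let $f:Y\to V^0$ be the $V^0$-component of $\omega_X$.

{\bf Step 1: $f$ has zero mean.} Put $c(Z)=\int_Y\omega_Z$, using the Haar measure. The derivative of $\omega_{Z_2}$ along $Z_1$ is $-Z_1\cdot\omega_{Z_2}+h^{-1}Z_1Z_2s$, and its integral is zero. Antisymmetrizing, we obtain
\[
c([Z_1,Z_2])=Z_1\cdot c(Z_2)-Z_2\cdot c(Z_1).
\]
By Whitehead's lemma, $c(Z)=Z\cdot P_0$ for some $P_0\in V$. Thus $c(X)\in V^+\oplus V^-$, and $\int_Yf=0$.

{\bf Step 2: $f$ has bounded integral along some arbitrarily long orbit segments.} Let $S\subset V^0$ be the set of integrals of $f$ along orbit segments. Fix an inner product on $V^0$. Let $N$ be the subspace of vectors $e$ such that $\langle e,S\rangle$ is bounded.

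We claim that if $\langle e,S\rangle$ is bounded above, then $e\in N$. The function
\[
b(y)=\sup_{T\geq0}\int_0^T\langle e,f(ya_t)\rangle\,dt
\]
is bounded and measurable. For each $T\geq0$, it satisfies
\[
b(y)\geq\int_0^T\langle e,f(ya_t)\rangle\,dt+b(ya_T).
\]
By Step 1, both sides have the same mean, so equality holds almost everywhere. The integral on the right is therefore at most $\sup b$ in absolute value, for almost all $y$ and, by continuity, for all $y$. This proves the claim.

Let $W=N^\perp$. The projection of $S$ to $N$ is bounded, so we may assume that $W\neq0$. By the claim, $\langle e,S\rangle$ is unbounded below for every non-zero $e\in W$.

The flow is Anosov and mixing, and $f$ is Lipschitz. By the specification property~\cite{Bo1}, there is a constant $C_0$ with the following property. Given two orbit segments with lengths $T_1,T_2$ and integrals $I_1,I_2$, there is a segment of length at least $T_1+T_2$ whose integral is within $C_0$ of $I_1+I_2$.

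By compactness of the unit sphere of $W$, there is a finite family of segments such that, for every unit vector $e\in W$, the integral $I$ of one of them satisfies $\langle e,I\rangle\leq-C_0-1$. Choose $M$ so that $|I|+C_0\leq M$ for the whole family.

We now lengthen a segment repeatedly. If its integral has $W$-component $x$, we append the member of the family associated to $e=x/|x|$, or any member if $x=0$. The new component $x'$ satisfies
\[
|x'|^2\leq|x|^2-2|x|+M^2.
\]
Thus the integrals remain bounded while the lengths tend to infinity.

{\bf Step 3: the action is not proper.} Lift one of these segments to $ha_t$, $0\leq t\leq T$. Write $ha_T=\gamma h'$, where $\gamma\in\Delta$ and $h,h'$ lie in a fixed compact set. For $P\in V$, set
\[
p(t)=(ha_t)^{-1}\big(P-s(ha_t)\big).
\]
As $P$ varies, these are exactly the solutions of $\dot p=-Xp-\omega_X(ha_t)$.

Take the solution whose components satisfy $p^+(0)=0$, $p^0(0)=0$ and $p^-(T)=0$. Since $\omega_X$ is bounded, $p^+$ and $p^-$ are bounded on $[0,T]$, independently of the segment. By Step 2, $p^0(T)$ is bounded as well.

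The points $P=s(h)+hp(0)$ and $P'=s(h')+h'p(T)$ therefore lie in a fixed compact set, and $P=\gamma P'+u(\gamma)$. As $T\to\infty$, infinitely many elements $\gamma$ occur.
\end{proof}

\section{Main theorem}\label{sec:main}

We can now prove the result announced in the introduction.

\begin{mainthm}
Let $\Gamma\subset\PSL(2,\C)$ be a non-elementary convex cocompact group which is a free product of closed surface groups and infinite cyclic groups. The following are equivalent:
\begin{enumerate}
\item $\Gamma$ has a proper affine deformation on some finite-dimensional real representation of $\PSL(2,\C)$;
\item $\Gamma$ has a proper affine deformation on a finite direct sum of representations $\Sym^{2k-2}(\C^2)$, $k\geq 2$;
\item the limit set of $\Gamma$ contains no round circle.
\end{enumerate}
\end{mainthm}

\begin{proof}
The group $\Gamma$ is torsion-free and of cohomological dimension at most two. It is thus not a cocompact lattice, and $\Omega\neq\emptyset$.

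The limit set is equivariantly homeomorphic to the Gromov boundary of $\Gamma$. By the description of the boundary of a free product (see~\cite{MS}), each component of $\Lambda$ is either a point or the limit set of a conjugate of a surface factor. Free factors are quasiconvex, so these conjugates are convex cocompact. Their limit sets are Jordan curves, and there are countably many of them.

Clearly (2) implies (1).

Suppose that (3) fails. A round circle in $\Lambda$ lies in one of the Jordan curves, so it equals that curve. A subgroup of index at most two in the corresponding surface group is then conjugate to a cocompact lattice in $\PSL(2,\R)$. By Proposition~\ref{prop:mess}, this subgroup acts non-properly in every affine deformation, so (1) fails.

Finally, suppose that (2) fails. By Proposition~\ref{prop:proper}, there is a non-zero balanced current $\mu$. By Lemma~\ref{lem:components}, it is the sum of the measures $\mu_C$ over the countably many Jordan curve components $C$, and each $\mu_C$ is balanced. One of them is non-zero. By Proposition~\ref{prop:round}, the corresponding curve is a round circle, so (3) fails.
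\end{proof}

The limit set of a Schottky group is totally disconnected, and that of a quasi-Fuchsian closed surface group is a round circle only when the group is Fuchsian. This gives the last sentence of Theorem~\ref{thm:main}.

Proposition~\ref{prop:proper} and Lemma~\ref{lem:components} hold for every torsion-free, non-elementary convex cocompact group with $\Omega\neq\emptyset$. We do not know whether the equivalence of (1) and (3) extends to all such groups, for instance when the limit set is a Sierpi\'nski carpet.

\begin{thebibliography}{99}

\bibitem{Be} Bers, L., {\em Inequalities for finitely generated Kleinian groups,} J.\ Analyse Math.\ {\bf 18} (1967), 23--41.

\bibitem{Bon} Bonahon, F., {\em The geometry of Teichm\"uller space via geodesic currents,} Invent.\ Math.\ {\bf 92} (1988), 139--162.

\bibitem{Bo1} Bowen, R., {\em Periodic orbits for hyperbolic flows,} Amer.\ J.\ Math.\ {\bf 94} (1972), 1--30.

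\bibitem{Bo2} \bysame, {\em Hausdorff dimension of quasi-circles,} Publ.\ Math.\ IH\'ES {\bf 50} (1979), 11--25.

\bibitem{BCS} Bridgeman, M., Canary, R.\ and Sambarino, A., {\em Bending, entropy and proper affine actions of surface groups,} arXiv:2602.20146 (2026).

\bibitem{DGK} Danciger, J., Gu\'eritaud, F.\ and Kassel, F., {\em Proper affine actions for right-angled Coxeter groups,} Duke Math.\ J.\ {\bf 169} (2020), 2231--2280.

\bibitem{Dr} Drumm, T., {\em Linear holonomy of Margulis space-times,} J.\ Differential Geom.\ {\bf 38} (1993), 679--690.

\bibitem{Ga} Gamelin, T., ``Uniform Algebras,'' Prentice-Hall (1969).

\bibitem{GLM} Goldman, W., Labourie, F.\ and Margulis, G., {\em Proper affine actions and geodesic flows of hyperbolic surfaces,} Ann.\ of Math.\ {\bf 170} (2009), 1051--1083.

\bibitem{GM} Goldman, W.\ and Margulis, G., {\em Flat Lorentz 3-manifolds and cocompact Fuchsian groups,} Contemp.\ Math.\ {\bf 262} (2000), 135--145.

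\bibitem{L} Labourie, F., {\em Fuchsian affine actions of surface groups,} J.\ Differential Geom.\ {\bf 59} (2001), 15--31.

\bibitem{Mar} Margulis, G., {\em Free properly discontinuous groups of affine transformations,} Dokl.\ Akad.\ Nauk SSSR {\bf 272} (1983).

\bibitem{MS} Martin, A.\ and \'Swi\c{a}tkowski, J., {\em Infinitely-ended hyperbolic groups with homeomorphic Gromov boundaries,} J.\ Group Theory {\bf 18} (2015), 273--289.

\bibitem{Me} Mess, G., {\em Lorentz spacetimes of constant curvature,} Geom.\ Dedicata {\bf 126} (2007), 3--45.

\bibitem{S} Smilga, I., {\em Proper affine actions on semisimple Lie algebras,} Ann.\ Inst.\ Fourier {\bf 66} (2016), 785--831.

\end{thebibliography}
\end{document}
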